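\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\w}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{Uncertainty constants and wavelet forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Meyer wavelet basis has bounded uncertainty constants of every order.
We prove that the wavelet geometry is the only one that allows this. Let $p>2d$. A sequence of time-frequency tiles carries an orthonormal basis of $L_2(\R^d)$ with uniformly bounded moments of order $p$ if and only if, up to a bounded displacement and an exchange of time and frequency, it is a union of wavelet trees that satisfies a packing condition and covers almost all of $\R^d$. No group structure is assumed. On the line, the upper limit of the Heisenberg uncertainty constants of every such basis is at least $3/2$. Both statements fail for $d=1$, $p=2$.
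\end{abstract}

\section{Introduction}

A function with a moderate uncertainty constant occupies a box of moderate volume in the time-frequency space. The position and the proportions of the box may be arbitrary. For an orthonormal basis the boxes have to fit together, and this leads to the problem
\begin{equation}\label{prob}
\begin{array}{c}
\mbox{\textit{to describe all arrangements of boxes on which}}\\
\mbox{\textit{an orthonormal basis can be uniformly localized.}}
\end{array}
\end{equation}
We measure localization by moments of order $p$ (see Section \ref{note}). The classical uncertainty constant corresponds to $p=2$.

Balian \cite{Bal} and Low \cite{Low} showed that the lattice time-frequency shifts of one function with a finite uncertainty constant never form an orthonormal basis. Meyer \cite{M} avoided this obstruction by using boxes of different proportions: his wavelet basis is uniformly localized for every $p$. Bourgain \cite{Bo} found an orthonormal basis of $L_2(\R)$ with congruent boxes and with uncertainty constants arbitrarily close to the Heisenberg bound $1/2$. He also reported Steger's observation that congruent boxes are impossible for $p>2$. Gr\"ochenig and Malinnikova \cite{GM} gave a full proof of this, for Riesz bases of $L_2(\R^d)$ and $p>2d$. These negative results do not apply when the proportions vary.

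More is known inside the class of wavelets. Battle \cite{Bat2} proved that a wavelet with zero mean and zero frequency centre has uncertainty constant at least $3/2$. Chui and Wang \cite{ChW} showed that the constants of the Daubechies and spline families are unbounded, and Lebedeva \cite{L} constructed exponentially decaying wavelets of growing smoothness whose constants converge to those of a Meyer wavelet. Auscher \cite{Au} showed that a well localized wavelet comes from a multiresolution analysis. In all these works the wavelet structure is a hypothesis. Wilson bases \cite{DJJ} and the wavelet packets of Villemoes \cite{V} follow other arrangements, but their localization is measured around two opposite frequencies, which does not control the uncertainty constants.

In the present paper we solve problem (\ref{prob}) for every $p>2d$ (Theorem \ref{main}). The wavelet structure turns out to be a consequence of localization. After a possible exchange of time and frequency, every box of the basis lies near the top of a complete infinite wavelet tree, all of whose boxes lie near boxes of the basis. Conversely, every union of such trees that satisfies a packing condition and a covering condition carries a basis. As an application we find all partitions of the frequency space that admit uniformly localized orthonormal wave packets (Corollary \ref{packets}). We also prove that Battle's constant $3/2$ is a lower bound for all orthonormal bases of $L_2(\R)$ that are localized with some $p>2$. By Bourgain's example, neither result holds on the line for $p=2$. For $d>1$ our boxes are products of two cubes. Riesz bases are not considered.

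The necessity proof uses the Fredholm index of a projection from the theory of the quantum Hall effect \cite{ASS,BES}. It is known that invariants of this kind vanish for a projection whose range has a basis localized at one fixed scale \cite{MMP,LS,LT,RP}. Our proof of that step, by comparison with a diagonal operator, is close to \cite[Section 8]{Bols}. The new point is that the projection onto \emph{all} basis functions coarser than a given scale has an index as well, and that this one integer fixes the direction in which the trees grow. Trees of tiles go back to Fefferman \cite{F}.

\section{Notations and auxiliary results}\label{note}

We write $(f,h)$ and $\|f\|$ for the inner product and the norm of $L_2$, and put $\jp z:=(1+|z|^2)^{1/2}$. The Fourier transform is $\widehat f(\w):=\int_{\R^d} f(t)e^{-it\cdot\w}dt$. The \emph{uncertainty constant of order $p$} is $\Delta_{p,f}\Delta_{p,\widehat f}$, where
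$$
\Delta_{p,f}^p:=\|f\|^{-2}\inf_{x\in\R^d}\int_{\R^d}|t-x|^p|f(t)|^2dt .
$$
For $p=2$ the index $p$ is omitted. For $z=(x,\xi)\in\R^{2d}$ and $j\in\R$ put
$$
\pi(z)f(t):=e^{i\xi\cdot t}f(t-x),\qquad D_jf(t):=2^{jd/2}f(2^jt).
$$

A \emph{tile} of level $j=j_P\in\Z$ is a set
$$
P=I_P\times\Omega_P=2^{-j}(k+[0,1)^d)\times2^j(l+[0,1)^d),\qquad k,l\in\Z^d.
$$
Put $x_P:=2^{-j}k$, $\xi_P:=2^jl$ and $U_P:=D_j\pi(k,l)$. The tiles of one level are identified with the pairs $(k,l)$, and $O:=[0,1)^{2d}$. The \emph{transposed tile} is $P^t:=\Omega_P\times I_P$. The antiunitary involution $\mathcal Jf:=(2\pi)^{-d/2}\overline{\widehat f}$ satisfies $\mathcal JU_P=U_{P^t}\mathcal J$ up to a unimodular constant.

Let $\lambda P$ be the closed box obtained by dilating $P$ about its centre by the factor $\lambda$. Denote by $\rho(P,Q)$ the least $\lambda\ge1$ with $P\subset\lambda Q$ and $Q\subset\lambda P$. Then
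\begin{equation}\label{count}
\rho(P,P'')\le\rho(P,P')\rho(P',P''),\qquad
\#\{Q:\rho(P,Q)\le\lambda\}\le C\lambda^{2d+1}.
\end{equation}
Thus $\log\rho$ is a metric. The words ``at bounded distance'', applied to tiles, refer to it. For a family $\Lambda$ of tiles, $\rho(Q,\Lambda):=\inf_{P\in\Lambda}\rho(Q,P)$.

Let $g(t):=\pi^{-d/4}e^{-|t|^2/2}$, $V_hf(z):=(2\pi)^{-d/2}(f,\pi(z)h)$ and $V:=V_g$. Then $\|V_hf\|=\|h\|\|f\|$, so $V$ is an isometry into $L_2(\R^{2d})$. If $q$ is a bounded function with compact support, the operator $qV$ is Hilbert--Schmidt. For $s\ge0$ put
$$
\|f\|_{(s)}:=\|\jp z^sVf\|,\qquad \|f\|_{P,s}:=\|U_P^{-1}f\|_{(s)}.
$$
The norm $\|f\|_{(s)}$ is equivalent to $\|\jp t^sf\|+\|\jp\w^s\widehat f\|$ (see \cite[Chapter 11]{G}), and a set bounded in it is precompact in the norms of smaller order. We have
\begin{gather}
\|f\|_{((1-\theta)s)}\le\|f\|^\theta\|f\|_{(s)}^{1-\theta},\qquad 0\le\theta\le1,\label{hold}\\
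\|f\|_{P,s}\le C_s\rho(P,Q)^s\|f\|_{Q,s},\label{move}\\
|(f,h)|\le C_s\rho(P,Q)^{-s}\|f\|_{P,s}\|h\|_{Q,s}\quad\mbox{if }j_P=j_Q.\label{decay}
\end{gather}
These follow, respectively, from H\"older's inequality, from the equivalence of norms, and from $\jp{z'-z''}\le2\jp{z-z'}\jp{z-z''}$.

\begin{defi}
An orthonormal system $(e_n)$ is \emph{$p$-localized} on a sequence of tiles $(P_n)$ if $\sup_n\|e_n\|_{P_n,p/2}<\infty$.
\end{defi}

A system has bounded uncertainty constants of order $p$ exactly when it is $p$-localized on some sequence of tiles. To find $P_n$, take the level $j$ with $2^{-j}$ comparable to $\Delta_{p,e_n}$ and the tile containing the pair of minimizing centres. By (\ref{move}), a bounded displacement of the tiles does not affect localization.

From now on $p>2d$ and $a:=p/2$, and we fix $\delta\in(0,1)$ with $(1-\delta)a>d$. Then also $a-\delta>d$. The next three lemmas are standard; for the first and the third compare \cite{GM}.

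\begin{lem}\label{synth}
Let $s>d$, and let the points $z_n\in\Z^{2d}$ have bounded multiplicity. Then
$\|\sum_nH_n\|^2\le C\sum_n\|\jp{\cdot-z_n}^sH_n\|^2$ for $H_n\in L_2(\R^{2d})$. In particular, for tiles $P_n$ of one level and of bounded multiplicity,
$$
\Big\|\sum_nc_nh_n\Big\|\le C\|c\|_{\ell_2}\sup_n\|h_n\|_{P_n,s}.
$$
\end{lem}

\textbf{Proof.} Apply the Cauchy--Schwarz inequality pointwise and use $\sum_n\jp{z-z_n}^{-2s}\le C$. $\Box$

\begin{lem}\label{point}
If $\|f\|_{(a)}\le1$, then both $h=f$ and $h=\widehat f$ satisfy
$\int\jp t^{a/2}|h(t)|dt\le C$ and $|h(t)|\le C\jp t^{-a/2}$. In particular, such functions $f$ are uniformly equicontinuous.
\end{lem}

\textbf{Proof.} The first bound follows from the Cauchy--Schwarz inequality, since $a>d$. From $f=V^*Vf$ we get
$$
|f(t)|^2\le C\iint\jp x^{-a}\jp\xi^{-a}g(t-x)^2dx\,d\xi\le C\jp t^{-a}.
$$
The same applies to $\widehat f$. $\Box$

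\begin{lem}\label{pack}
If an orthonormal system is $p$-localized on $(P_n)$, then
$\#\{n:P_n\subset A\times B\}\le C|A||B|$ for all cubes $A,B\subset\R^d$. In particular, $(P_n)$ has bounded multiplicity.
\end{lem}

\textbf{Proof.} Let $T$ be the cut-off to $\lambda B$ in frequency followed by the cut-off to $\lambda A$ in time. For a large fixed $\lambda$, Chebyshev's inequality gives $\|Te_n\|\ge1/2$ whenever $P_n\subset A\times B$. The squared Hilbert--Schmidt norm of $T$ is $(2\pi)^{-d}\lambda^{2d}|A||B|$. $\Box$

\section{Wavelet forests and the main theorem}

A tile $Q$ is a \emph{descendant} of $P$ if $I_Q\subset I_P$ and $\Omega_Q\supset\Omega_P$. There are $2^{rd}$ descendants of level $j_P+r$, and they cover $P$. All the descendants of $P$ form the \emph{tree} with top $P$. Up to bounded distance, these are the tiles of the wavelets living on $I_P$, modulated by the frequency $\xi_P$.

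\begin{defi}
A set $\F$ of tiles is a \emph{wavelet forest} if
\begin{itemize}
\item[{\rm(F1)}] every descendant of a tile of $\F$ belongs to $\F$;
\item[{\rm(F2)}] $\#\{P\in\F:P\subset A\times B\}\le C|A||B|$ for all cubes $A,B$;
\item[{\rm(F3)}] the cubes $I_P$, $P\in\F$, cover almost all of $\R^d$.
\end{itemize}
A sequence $(P_n)$ is \emph{of wavelet type} if some wavelet forest can be enumerated without repetitions as $(Q_n)$ so that $\sup_n\rho(P_n,Q_n)<\infty$.
\end{defi}

The Meyer basis corresponds to the forest $\{P:\xi_P=0\}$. Another forest on the line consists of all $P$ for which $\Omega_P$ meets the ternary Cantor set. One may also divide $\R^d$ into dyadic cubes and put one tree, with an arbitrary frequency, over each cube.

The rest of the paper proves the following theorem.

\begin{teo}\label{main}
Let $p>2d$, and let $(P_n)$ be a sequence of tiles.
\begin{enumerate}
\item If an orthonormal basis of $L_2(\R^d)$ is $p$-localized on $(P_n)$, then $(P_n)$ or $(P_n^t)$ is of wavelet type (Theorem \ref{nec}).
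\item If $(P_n)$ or $(P_n^t)$ is of wavelet type, then some orthonormal basis of $L_2(\R^d)$ is $p$-localized on $(P_n)$ (Theorem \ref{suf}).
\item For $d=1$, every orthonormal basis $(e_n)$ with bounded uncertainty constants of order $p$ satisfies
$\limsup_{n\to\infty}\Delta_{e_n}\Delta_{\widehat{e_n}}\ge3/2$ (Theorem \ref{low}).
\end{enumerate}
\end{teo}

In particular, the answer to problem (\ref{prob}) is the same for all $p>2d$. Since the levels of a forest are unbounded, item 1 contains the theorem of Steger and Gr\"ochenig--Malinnikova for orthonormal bases.

We begin with two properties of forests.

\begin{lem}\label{thin}
For a wavelet forest $\F$ there are $C,\eta>0$ with the following property. If $I$ is a dyadic cube of side $2^{-j}$ and $B$ is a cube of side $2^jL$, $L\ge1$, then at most $CL^{d-\eta}$ tiles $I\times\Omega\in\F$ have $\Omega\cap B\neq\emptyset$.
\end{lem}

\textbf{Proof.} Let $N_r$ be the largest number of tiles $I\times\Omega\in\F$ with $\Omega\subset B$, over all $j$, all $I$ and all dyadic $B$ of side $2^{j+r}$. For each $i=0,\dots,r$, the descendants of level $j+i$ of these tiles lie in $I\times B$ and cover them. All tiles have volume one, so (F1) and (F2) give $(r+1)N_r\le C2^{rd}$.

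Next, fix a dyadic cube $I'\subset I$ of side $2^{-j-r}$. Every $I\times\Omega\in\F$ has a descendant $I'\times\Omega'\in\F$, and each $\Omega'$ arises from at most $N_r$ cubes $\Omega$. Hence $N_{r+s}\le N_rN_s$. Choose $r$ with $N_r\le2^{rd-1}$ and put $\eta:=1/r$. $\Box$

The next argument is of the kind used by Whyte \cite{W} for non-amenable spaces.

\begin{lem}\label{match}
Let $\F$ be a wavelet forest, and let $(P_n)$ have bounded multiplicity. Suppose that $\rho(P_n,\F)$ is bounded and that $\rho(Q,\{P_n\})$ is bounded for $Q\in\F$. Then $\F$ has an enumeration $(Q_n)$ without repetitions such that $\sup_n\rho(P_n,Q_n)<\infty$.
\end{lem}

\textbf{Proof.} Assign to each index a nearby tile of $\F$, and to each tile of $\F$ a nearby index. By (\ref{count}), both maps are at most $K$-to-one for some $K$. By Lemma \ref{thin}, a tile is a descendant of at most $C2^{r(d-\eta)}$ tiles of $\F$ whose level is smaller by $r$. So for a large fixed $r$, every finite set $S\subset\F$ has at least $K\#S$ descendants in the $r$-th generation.

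Join $n$ to $Q\in\F$ if $\rho(P_n,Q)\le\lambda$. For large $\lambda$ this locally finite bipartite graph satisfies Hall's condition on both sides. Hall's theorem gives injections along edges in both directions, and the Schr\"oder--Bernstein construction gives a bijection along edges. $\Box$

\begin{cor}\label{packets}
Let $\mathcal D$ be a family of disjoint dyadic cubes that covers almost all of $\R^d$, and let $p>2d$. The tiles $P$ with $\Omega_P\in\mathcal D$ carry a $p$-localized orthonormal basis if and only if there is $C$ such that for every $\Omega\in\mathcal D$ some $\Omega'\in\mathcal D$ satisfies
$$
|\Omega'|>|\Omega|,\qquad \Omega'\subset C\Omega .
$$
\end{cor}

\textbf{Proof.} Suppose that a basis exists. If the transposed tiles were of wavelet type, every point of some cube would be a limit of arbitrarily small members of $\mathcal D$. This fails at interior points of members of $\mathcal D$. So the tiles themselves are of wavelet type. Given $\Omega$, pass from a tile $I\times\Omega$ to a nearby tile of the forest, then to a descendant in a large fixed generation, and then to a nearby tile $I'\times\Omega'$ with $\Omega'\in\mathcal D$. This $\Omega'$ is as required.

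Conversely, iterate the map $\Omega\mapsto\Omega'$. The sides grow geometrically with bounded ratios. Hence every descendant of one of the given tiles is at bounded distance from one of the given tiles. The given tiles are disjoint, so the set of all their descendants satisfies (F2) and is a wavelet forest. Apply Lemma \ref{match} and Theorem \ref{main}. $\Box$

For example, bands of width comparable to $\jp\xi^\alpha$, $0\le\alpha\le1$, admit such a basis only for $\alpha=1$.

\section{Scale projections and their index}

In this section and the next, $(e_n)$ is an orthonormal basis that is $p$-localized on $\Lambda=(P_n)$. We write $j_n,x_n,\xi_n$ for the parameters of $P_n$ and put $f_n:=U_{P_n}^{-1}e_n$. Let $E_j$ be the orthogonal projection onto the closed span of the $e_n$ with $j_n=j$. For a tile $Q$ put
$$
\Pi_j:=\sum_{i<j}E_i,\qquad \Pi^Q:=U_Q^{-1}\Pi_{j_Q}U_Q .
$$
The basis $(U_Q^{-1}e_n)$ is $p$-localized, uniformly in $Q$, on tiles $P_n'$ of levels $j_n-j_Q$ with $\rho(P_n',O)$ comparable to $\rho(P_n,Q)$. We call the passage to this basis \emph{renormalization at $Q$}. The projection $\Pi_0$ of the renormalized basis is $\Pi^Q$.

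For each fixed $j$ we have
\begin{equation}\label{far}
\sum_{n:\ j_n=j,\ \rho(P_n,O)>\lambda}|(f,e_n)|^2\to0\quad\mbox{as }\lambda\to\infty,
\end{equation}
uniformly over all renormalizations and over $f$ in a compact subset of $L_2$. For a Schwartz function $f$ this follows from (\ref{decay}) and Lemma \ref{pack}. The general case follows from Bessel's inequality.

For a bounded continuous function $h$, let $h^\flat$ be the operator $e_n\mapsto h(x_n)e_n$. Call an orthogonal projection $\Pi$ \emph{local} if $\|[\pi(z),\Pi]\|\le C|z|^\delta$ for all $z$.

\begin{lem}\label{local}
For $h(t)=e^{i\theta\cdot t}$ we have
\begin{equation}\label{mod}
\|(h-h^\flat)(1-\Pi_j)\|\le C(2^{-j}|\theta|)^\delta .
\end{equation}
Also $\|(1-\Pi_j)\pi(y,0)\Pi_j\|\le C(2^j|y|)^\delta$. The projections $\Pi^Q$ are local with a common constant.
\end{lem}

\textbf{Proof.} We claim that $\|(h-h^\flat)E_j\|\le C(2^{-j}|\theta|)^\delta$. By dilation we may take $j=0$, and then we may assume $|\theta|\le1$. We have
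$$
(h-h^\flat)e_n=h(x_n)U_{P_n}\big((h-1)f_n\big),
$$
where $\|(h-1)f_n\|\le C|\theta|$ and $\|(h-1)f_n\|_{(a)}\le C$. Now (\ref{hold}) and Lemma \ref{synth} with $s=(1-\delta)a$ prove the claim. Summation over the levels $\ge j$ gives (\ref{mod}).

In the same way, on the range of $E_i$ the translation $\pi(y,0)$ differs from $e_n\mapsto e^{-iy\cdot\xi_n}e_n$ by at most $C(2^i|y|)^\delta$. Summation over $i<j$ gives the second estimate, since diagonal operators commute with $\Pi_j$.

For $j=0$ we have thus bounded one off-diagonal block, with respect to $\Pi_0$, of every modulation and every translation. Changing the signs of $\theta$, $y$ and taking adjoints bounds the other block. So $\Pi_0$ is local, and renormalization finishes the proof. $\Box$

\begin{lem}\label{scalar}
If $\rho(Q_\nu,\Lambda)\to\infty$, then a subsequence of $\Pi^{Q_\nu}$ converges strongly to $0$ or to $1$.
\end{lem}

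\textbf{Proof.} Write $\Pi^\nu$ and $E_j^\nu$ for the projections $\Pi_0$ and $E_j$ after renormalization at $Q_\nu$. For $f\in L_2$,
$$
\|\pi(z)\Pi^\nu f-\Pi^\nu f\|\le C|z|^\delta\|f\|+\|\pi(z)f-f\|.
$$
A bounded subset of $L_2$ on which translations and modulations are equicontinuous is precompact \cite{P}. Hence a subsequence of $\Pi^\nu$ converges strongly to an orthogonal projection $\Pi$.

By (\ref{far}), $E_j^\nu\to0$ strongly for each $j$. By (\ref{mod}), for every $r\ge1$,
$$
\|\Pi^\nu\pi(0,\theta)(1-\Pi^\nu)f\|\le\sum_{0\le j<r}\|E^\nu_jf\|+C(2^{-r}|\theta|)^\delta\|f\|.
$$
So $\Pi\pi(0,\theta)(1-\Pi)=0$ for all $\theta$. Similarly $(1-\Pi)\pi(y,0)\Pi=0$ for all $y$. Thus $\Pi$ commutes with all $\pi(z)$, and therefore it is a scalar. $\Box$

We now show that the two limits cannot both occur. Put $\zeta:=x-i\xi\in\mathbb C^d$. On the exterior algebra generated by $d\zeta_1,\dots,d\zeta_d$, let $\epsilon(z)$ be the exterior multiplication by $\sum_k\overline{\zeta_k}\,d\zeta_k$. Then $(\epsilon+\epsilon^*)^2=|z|^2$. Fix a smooth positive radial function $\vartheta$ equal to $1/|z|$ for $|z|\ge1$. Let $\sigma(z)$ be the operator $\vartheta(z)(\epsilon(z)+\epsilon(z)^*)$ from the even forms to the odd forms, and put $\sigma_R(z):=\sigma(z/R)$ for $R\ge1$. We regard $\sigma(z)$ as a square matrix of order $2^{d-1}$. It is unitary for $|z|\ge1$. For $d=1$ it is simply $\vartheta(z)(x+i\xi)$. Scalar operators act on vector functions componentwise.

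\begin{lem}\label{index}
For a local projection $\Pi$, the operator $T_R:=\Pi V^*\sigma_RV\Pi$ on the range of $\Pi$ is Fredholm. Its index, denoted by $\ind\Pi$, does not depend on $R$ and has the following properties.
\begin{enumerate}
\item If $\Pi$, $\Pi'$ are local and $\Pi\Pi'=0$, then $\ind(\Pi+\Pi')=\ind\Pi+\ind\Pi'$.
\item If $\Pi^\nu$ are local with a common constant and tend strongly to $0$, then $\ind\Pi^\nu=0$ for large $\nu$.
\item $\ind(U^{-1}\Pi U)=\ind\Pi$ for $U=D_s\pi(w)$.
\item $\ind 1=1$.
\item $\ind E_j=0$ for every $j$.
\end{enumerate}
\end{lem}

\textbf{Proof.} Put $\widetilde\Pi:=V\Pi V^*$. We have $V_{\pi(w)g}\pi(w)=\chi_wV$, where $\chi_w$ is a character of $\R^{2d}$ whose frequency is a rotation of $w$. Since $\|V_{\pi(w)g}-V\|\le C|w|$, locality gives $\|[\chi_w,\widetilde\Pi]\|\le C|w|^\delta$. The function $\sigma_1-\sigma_2$ is smooth and has compact support. By Fourier inversion,
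$$
\|[\sigma_R-\sigma_{2R},\widetilde\Pi]\|\le CR^{-\delta},
$$
and this commutator is compact. As $\sigma(0)=0$, the series $\sum_{i\ge0}(\sigma_{2^iR}-\sigma_{2^{i+1}R})$ converges to $\sigma_R$ pointwise and boundedly. Therefore $[\sigma_R,\widetilde\Pi]$ is compact and has norm at most $CR^{-\delta}$.

The function $q_R:=1-\sigma_R^*\sigma_R=1-\sigma_R\sigma_R^*$ has compact support. Both $T_R^*T_R$ and $T_RT_R^*$ differ from
\begin{equation}\label{TT}
\Pi-\Pi V^*q_RV\Pi
\end{equation}
by compact operators of norm at most $CR^{-\delta}$. So $T_R$ is Fredholm. The difference $T_R-T_1$ is compact, so the index does not depend on $R$.

1. The off-diagonal blocks are compact, since $\widetilde{\Pi'}\sigma\widetilde\Pi=\widetilde{\Pi'}[\sigma,\widetilde\Pi]$.

2. Fix a large $R$. The operator $V^*q_RV$ is compact, so the second term of (\ref{TT}) tends to zero in norm. Then $T_R$ is invertible for large $\nu$.

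3. All the projections $U^{-1}\Pi U$ are local. The index in question is that of the compression of
$$
UV^*\sigma VU^{-1}=V_{D_sg}^*\,\sigma\big((2^sx,2^{-s}\xi)-w\big)V_{D_sg}
$$
to the range of $\Pi$. This operator is norm continuous in $(s,w)$, because $\jp z|\nabla\sigma|$ is bounded.

4. This is the classical Bott index; compare \cite{BdM}. Here is the computation. The range of $V$ consists of the square integrable functions $e^{-ix\cdot\xi/2-|\zeta|^2/4}H(\zeta)$ with $H$ entire. The compression of $\overline{\zeta_k}$ acts on polynomials as $2\partial/\partial\zeta_k$. By integration in polar coordinates, the compression of $\vartheta\overline{\zeta_k}$ acts on homogeneous polynomials of degree $n$ as $c_n\partial/\partial\zeta_k$ with $c_n>0$. So the compression $\partial'$ of $\vartheta\epsilon$ is the exterior derivative, multiplied by a positive constant in each degree. The space of forms is the orthogonal sum of finite-dimensional subspaces on which the degree of the coefficients plus the degree of the form is constant. They are invariant under $\partial'$ and its adjoint. By the Poincar\'e lemma, $\partial'$ is exact on each of them except the constants. Hence the kernel of $\partial'+(\partial')^*$ consists of the constants, which are even forms.

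5. The projection $E_j=\Pi_{j+1}-\Pi_j$ is local, and by item 3 we may take $j=0$. Put $z_n:=(x_n,\xi_n)$. Let $B_R$ be the block diagonal operator $e_n\otimes v\mapsto e_n\otimes\sigma_R(z_n)v$ on the range of $E_0$. It differs from a unitary operator by an operator of finite rank. We have $\|\sigma_R(z)-\sigma_R(z_n)\|\le C(|z-z_n|/R)^\delta$, so Lemma \ref{synth} with $s=a-\delta$ gives $\|T_R-B_R\|\le CR^{-\delta}$. For large $R$ this is less than $1$, and the index is zero. $\Box$

\begin{teo}\label{dich}
At least one of the bases $(e_n)$ on $(P_n)$ and $(\mathcal Je_n)$ on $(P_n^t)$ has the property
\begin{equation}\label{W}
\Pi^Q\to0\ \mbox{ strongly as }\ \rho(Q,\Lambda)\to\infty .
\end{equation}
\end{teo}

\textbf{Proof.} By items 1, 3 and 5 of Lemma \ref{index}, the integer $c:=\ind\Pi^Q$ does not depend on $Q$. If the limit $0$ occurs in Lemma \ref{scalar}, then $c=0$ by item 2. If the limit $1$ occurs, then item 2 applied to $1-\Pi^{Q_\nu}$, together with items 1 and 4, gives $c=1$. So either (\ref{W}) holds, or $\Pi^Q\to1$ as $\rho(Q,\Lambda)\to\infty$.

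For the transposed basis, the projection attached to $Q^t$ is
$\mathcal J(1-\Pi^Q-U_Q^{-1}E_{j_Q}U_Q)\mathcal J$.
In the second case it tends to zero, by (\ref{far}). $\Box$

\section{The forest of a localized basis}

\begin{lem}\label{tree}
Suppose that (\ref{W}) holds. For every $\tau>0$ there is $\lambda$ with the following property. If $|e_n(x)|\ge\tau2^{j_nd/2}$, then $\rho(Q,\Lambda)\le\lambda$ for every tile $Q$ of level at least $j_n$ that contains $(x,\xi_n)$.
\end{lem}

\textbf{Proof.} Put $y:=2^{j_n}(x-x_n)$ and $r:=j_Q-j_n$. Then $|f_n(y)|\ge\tau$, so $|y|\le C_\tau$ by Lemma \ref{point}. For bounded $r$ the tile $Q$ is at bounded distance from $P_n$. So we may assume that $r$ exceeds a large number depending on $\tau$.

Up to a unimodular constant, the function $H:=2^{rd/2}U_Q^{-1}e_n$ equals
$$
e^{i\theta\cdot t}f_n(y'+2^{-r}t),\qquad|\theta|\le\sqrt d,\quad|y'-y|\le2^{-r}\sqrt d .
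$$
Renormalize at $Q$, keeping the notation $e_m,f_m,x_m$ for the new basis. The function $H$ is orthogonal to every $e_m$ of level $j\ge0$.

Take a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ for $|t|\le1$ and to $0$ for $|t|\ge2$. For $R\ge1$ put $u(t):=\chi(t/R)H(t)$. We claim that
\begin{equation}\label{fine}
\|(1-\Pi^Q)u\|^2\le CR^{d-\delta}.
\end{equation}
By Lemma \ref{point}, $|H|\le C$ and $\int\jp\w^{a/2}|\widehat u|\le C$, uniformly in $r$ and $R$. Let $e_m$ have level $j\ge0$ and tile $(k,l)$. Then
$$
|(u,e_m)|\le C2^{-jd/2}\int|\widehat u(\w)|\,|\widehat{f_m}(2^{-j}\w-l)|\,d\w\le C2^{-jd/2}\jp l^{-a/2}.
$$
Since $(H,e_m)=0$, we may also replace $\chi(t/R)$ by $\chi(t/R)-\chi(x_m/R)$ in $(u,e_m)$. As $\int|t|^{1/2}|f_m|\le C$, this gives
$$
|(u,e_m)|\le C2^{-jd/2}(2^jR)^{-1/2}.
$$
The two estimates together yield
$$
|(u,e_m)|^2\le C2^{-jd}\jp l^{-(1-\delta)a}(2^jR)^{-\delta}.
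$$
The condition $|x_m|\le4R$ allows at most $C(2^jR)^d$ values of $k$, and $(1-\delta)a>d$. So these $m$ contribute at most $CR^{d-\delta}$ to (\ref{fine}).

For the remaining $m$ we have $(u,e_m)=(u,(h-h^\flat)e_m)$, where $h(t):=\chi(t/(2R))$. By (\ref{mod}) and Fourier inversion, $\|(h-h^\flat)(1-\Pi^Q)\|\le CR^{-\delta}$. So these $m$ contribute at most $CR^{-2\delta}\|u\|^2\le CR^{d-2\delta}$. This proves (\ref{fine}).

If $r$ is large in terms of $\tau$ and $R$, equicontinuity gives $|H(t)|\ge\tau/2$ for $|t|\le R$. Then $\|u\|^2\ge c\tau^2R^d$. By (\ref{fine}), we can fix $R=R(\tau)$ so that $\|\Pi^Qu\|\ge1$. The functions $u$ obtained in this way are uniformly bounded, equicontinuous and supported in one ball. They lie in a compact subset of $L_2$, on which the convergence (\ref{W}) is uniform. Hence $\rho(Q,\Lambda)$ is bounded. $\Box$

\begin{teo}\label{nec}
If an orthonormal basis is $p$-localized on $(P_n)$, then $(P_n)$ or $(P_n^t)$ is of wavelet type.
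\end{teo}

\textbf{Proof.} By Theorem \ref{dich} we may assume (\ref{W}). The functions $f_n$ have norm one, are equicontinuous and have uniformly small tails. So there are $\tau>0$ and $r\ge0$ such that, for each $n$, we have $|e_n|\ge\tau2^{j_nd/2}$ on some dyadic cube $I_n$ of side $2^{-j_n-r}$. The tile $I_n\times\Omega_n$ with $\xi_n\in\Omega_n$ is at bounded distance from $P_n$. Let $\F$ be the union of the trees with these tops. Then (F1) holds.

Every descendant of $I_n\times\Omega_n$ contains a point $(x,\xi_n)$ with $x\in I_n$. By Lemma \ref{tree}, $\rho(Q,\Lambda)$ is bounded for $Q\in\F$. So (F2) follows from Lemma \ref{pack} and (\ref{count}).

By completeness, for almost every $x$ there is $n$ with $e_n(x)\ne0$. By Lemma \ref{tree}, the tiles of levels $j\ge j_n$ that contain $(x,\xi_n)$ stay at bounded distance from $\F$, with a bound depending on $x$. So $x$ is not a density point of the complement of $\bigcup_{P\in\F}I_P$. The Lebesgue density theorem gives (F3). It remains to apply Lemma \ref{match}. $\Box$

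\section{Construction of a basis on a given forest}

Fix a wavelet forest $\F$. We construct a sequence of almost nested spaces that follows $\F$, choose almost orthonormal bases of their successive differences, and orthogonalize the result.

Let $M=2^m$ be large. Only the levels $j\in m\Z$ are used. We describe the objects of level $0$ and omit their index. The objects of level $j$ are obtained by rescaling the forest so that level $j$ becomes level $0$, carrying out the same construction, and applying $D_j$ to the resulting functions.

In this section distances in $\R^d$ are taken in the maximum norm, and constants do not depend on $M$ or on the level. For operators, $X\approx Y$ means that $\|X-Y\|\le C_KM^{-K}$ for every $K$. We identify a family of functions $(u_\kappa)$ with the operator $c\mapsto\sum c_\kappa u_\kappa$ and call the $u_\kappa$ its columns. The family is \emph{localized} on tiles $P_\kappa$ if $\|u_\kappa\|_{P_\kappa,s}\le C$. Only finitely many orders $s$, determined by $p$ and $d$, will be needed, and $M$ is chosen after them.

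We use two consequences of (\ref{count}), (\ref{move}) and (\ref{decay}). First, for tiles $P$, $P_\kappa$ of one level and of bounded multiplicity, and for $s':=s+2d+1$,
\begin{equation}\label{oper}
\Big\|\sum_\kappa(f,u_\kappa)u_\kappa\Big\|_{P,s}\le C\|f\|_{P,s'}\sup_\kappa\|u_\kappa\|^2_{P_\kappa,s'} .
\end{equation}
Second, for tiles of arbitrary levels the matrix norm
$$
|G|_s:=\sup_\kappa\sum_{\kappa'}|G_{\kappa\kappa'}|\rho(P_\kappa,P_{\kappa'})^s
$$
is submultiplicative. For Hermitian $G$ it dominates the operator norm, and multiplying a family by $G$ increases its localization constant of order $s$ by a factor of at most $C|G|_s$.

\medskip
\textbf{Atoms.} Take a Schwartz function $\gamma$ with $\supp\widehat\gamma\subset[-1,1]^d$ and $\sum_{l\in\Z^d}|\widehat\gamma(\w-l)|^2=1$. The functions $\pi(k,l)\gamma$, $k,l\in\Z^d$, form a Parseval frame. Let $\varphi$ be the tensor power of a Meyer scaling function of the Schwartz class, with $\supp\widehat\varphi\subset(-5,5)^d$. The functions $\pi(k,\lambda)\varphi$, $k\in\Z^d$, $\lambda\in10\Z^d$, are orthonormal.

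For $l\in\Z^d$ let $G_l$ be the union of the cubes $I_P$ over all $P\in\F$ of level $-m$ with $\dist(l,\Omega_P)\le3$. These cubes have side $M$. Put
$$
G_l(b):=\{x:\dist(x,\R^d\setminus G_l)>b\},\qquad
\Sigma:=\{(k,l)\in\Z^{2d}:k\in G_l(M/4)\}.
$$
Choose smooth functions $\chi_l$ that equal $1$ on $G_l(M/8)$, are supported in $G_l(M/16)$, and have derivatives of each order bounded uniformly in $l$ and $M$.

For $k\in\Z^d$ let $\mathcal L_k$ be the set of all $l$ such that $(k',l)\in\Sigma$ for some $k'$ with $|k'-k|\le M$. Then
\begin{equation}\label{sparse}
\#(\mathcal L_k\cap B)\le CL^{d-\eta}\quad\mbox{for every cube $B$ of side $L\ge1$.}
\end{equation}
Indeed, only a bounded number of cubes $I_P$ are involved. Choose a unit dyadic subcube of each, pass to the descendants over it, and apply Lemma \ref{thin}.

Divide the frequency space into cubes of a large side $L$, independent of $M$. By (\ref{sparse}), we can assign to every $(k,l)\in\Sigma$ two \emph{spare frequencies} $\lambda_1(k,l),\lambda_2(k,l)\in10\Z^d$. They lie in the same cube as $l$, are at distance at least $10$ from $\mathcal L_k$, and are all distinct for fixed $k$. Let $A^0,S_1^0,S_2^0$ be the families
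$$
\pi(k,l)\gamma,\qquad\pi(k,\lambda_1(k,l))\varphi,\qquad\pi(k,\lambda_2(k,l))\varphi,\qquad(k,l)\in\Sigma .
$$
Let $A,S_1,S_2$ be obtained by multiplying the column with index $(k,l)$ by $\chi_l$. The columns of $A,S_1,S_2$ are called \emph{atoms}.

All six families are localized on the tiles $(k,l)$. Since $\chi_l=1$ within distance $M/8$ of $k$, Lemma \ref{synth} gives $A\approx A^0$ and $S_i\approx S_i^0$. The columns of $S_1^0$ and $S_2^0$ together are orthonormal. An entry of $(S_i^0)^*A^0$ vanishes if its time indices differ by at most $M$, because the spectra are disjoint. So (\ref{decay}) and the Schur test give
\begin{equation}\label{SA}
(S_i^0)^*A^0\approx0 .
\end{equation}

\medskip
\textbf{Scaling spaces.} Put $\Gamma:=(A^0)^*A^0$ and
$$
h_1(t):=\frac{\sin(\pi\sqrt t/2)}{\sqrt t},\qquad h_2(t):=\cos(\pi\sqrt t/2).
$$
These functions are entire, $th_1^2+h_2^2=1$, $h_1(1)=1$ and $h_2(1)=0$. Define a family indexed by $\Sigma\times\{1,2\}$:
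$$
\Phi':=\big(Ah_1(\Gamma)+S_1h_2(\Gamma),\ S_2\big).
$$
The norms $|\Gamma|_s$, and hence $|h_i(\Gamma)|_s$, are bounded. So $\Phi'$ is localized. By (\ref{SA}), $(\Phi')^*\Phi'\approx1$. The geometric mean of this bound and (\ref{decay}), taken entrywise, shows that $|(\Phi')^*\Phi'-1|_s\to0$ as $M\to\infty$. By the binomial series,
$$
\Phi:=\Phi'\big((\Phi')^*\Phi'\big)^{-1/2}
$$
is a localized orthonormal family, and $\Phi\approx\Phi'$. For the rest of this section, $\Pi_j:=\Phi_j\Phi_j^*$.

\begin{lem}\label{repr}
Let $R\ge1$ and $u(t)=R^{-d/2}e^{i\theta\cdot t}v((t-t_0)/R)$, where $v$ belongs to a fixed bounded subset of the Schwartz class. Suppose that the $R$-neighbourhood of $\supp u$ lies in $G_l(M/4)$ whenever $|l-\theta|\le2$. Then for every $K$
$$
\|(1-\Pi_0)u\|+\|(1-A^0(A^0)^*)u\|\le C_KR^{-K}.
$$
\end{lem}

\textbf{Proof.} Call $(k,l)\in\Z^{2d}$ good if $|l-\theta|\le2$ and $\dist(k,\supp u)\le R/2$. The coefficients $(u,\pi(k,l)\gamma)$ at the other pairs have $\ell_2$-norm $O(R^{-K})$. Indeed, those with $|l-\theta|>2$ depend only on the part of $\widehat u$ in $|\w-\theta|>1$. For the remaining boundedly many $l$, they involve only the values of $\gamma$ at $|t|>R/2$.

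Every good pair belongs to $\Sigma$. Let $c\in\ell_2(\Sigma)$ consist of the coefficients at the good pairs and of zeros elsewhere. Up to errors $O(R^{-K})$ we have $A^0c=u$ and $(A^0)^*u=c$. This gives the second estimate, and also $\Gamma c=c$ with the same accuracy. The functions $h_1(t)-1$ and $h_2(t)$ are divisible by $t-1$, so $h_1(\Gamma)c=c$ and $h_2(\Gamma)c=0$ with that accuracy too.

For a good pair, $\chi_l=1$ within distance $R/2$ of $k$. By Lemma \ref{synth}, $\|Ac-A^0c\|=O(R^{-K})$. Hence $\|\Phi'(c,0)-u\|=O(R^{-K})$. Since $\Phi'$ and $\Pi_0$ have the same range, the first estimate follows. $\Box$

\begin{lem}\label{nest}
For $r\ge1$ and every $K$,
\begin{equation}\label{N}
\|(1-\Pi_j)\Pi_{j-rm}\|\le C_KM^{-rK}.
\end{equation}
Moreover, $S_2^*\Phi_{-m}\approx0$. In the strong sense, $\Pi_j\to1$ as $j\to+\infty$ and $\Pi_j\to0$ as $j\to-\infty$.
\end{lem}

\textbf{Proof.} Take $j=0$ and $R:=M^r$. An atom $u$ of level $-rm$ with index $(k',l')$ has the form required in Lemma \ref{repr}, with $|\theta-l'/R|\le L/R$. Let $G'$ be the union of the cubes $I_P$ over all $P\in\F$ of level $-(r+1)m$ with $\dist(l'/R,\Omega_P)\le3/R$. The support of $u$ is at distance at least $RM/16$ from the complement of $G'$. The descendants of level $-m$ of such a tile $P$ belong to $\F$, their time cubes cover $I_P$, and their frequency cube contains $\Omega_P$. For $M\ge L+3$ it follows that
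\begin{equation}\label{incl}
G'\subset G_l\quad\mbox{whenever }|l-\theta|\le2 .
\end{equation}
Since $RM/16-R>M/4$ for large $M$, Lemma \ref{repr} applies to $u$.

Let $T$ be $1-\Pi_0$ or $1-A^0(A^0)^*$, and let $P_u$ be the tile of $u$. We have shown that $\|Tu\|=O(R^{-K})$. There is a tile $Q$ of level $0$ with $\rho(P_u,Q)\le CR$. So (\ref{move}) and (\ref{oper}) give $\|Tu\|_{P_u,2d+2}\le CR^C$. By (\ref{hold}), $\|Tu\|_{P_u,d+1}=O(R^{-K})$ for every $K$. The family $\Phi_{-rm}$ is the family of atoms multiplied by a bounded matrix, so Lemma \ref{synth} gives $\|T\Phi_{-rm}\|=O(R^{-K})$. This proves (\ref{N}). With $r=1$ and (\ref{SA}), it also proves $S_2^*\Phi_{-m}\approx0$.

Now fix $M$. Let $f$ be smooth and compactly supported in the interior of $I_P$, where $P\in\F$. For large $j$, Lemma \ref{repr} applies at level $j$ to $D_j^{-1}f$, with $\theta=0$ and with $R$ a small fixed multiple of $2^j$. So $\Pi_jf\to f$. By (F3), such functions span a dense subspace.

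Finally, let $f$ be any smooth function with compact support, and let $j<0$. Integration by parts bounds its inner product with an atom of level $j$ and index $(k,l)$ by $C_s2^{jd/2}\jp k^{-s}\jp{2^jl}^{-s}$. By (\ref{sparse}), the sum of the squares of these numbers is $O(2^{j\eta})$. So $\Pi_jf\to0$ as $j\to-\infty$. $\Box$

\medskip
\textbf{Wavelets.} We pass from the scaling spaces to their differences by a Householder reflection.

\begin{lem}\label{wav}
For $j\in m\Z$ there is a family $W_j=(w_\kappa)$, indexed by a set between $\Sigma_j\times\{1\}$ and $\Sigma_j\times\{1,2\}$, with the following properties.
\begin{enumerate}
\item $W_j^*W_j\approx1$ and $W_jW_j^*\approx\Pi_j-\Pi_{j-m}$.
\item $\Pi_{j-m}W_j=0$, and $W_j=\Pi_jB+\Pi_{j-m}B'$ with $\|B\|+\|B'\|\le C$.
\item $\|w_\kappa\|_{P_\kappa,s}\le CM^{C}$, where $P_\kappa\in\Sigma_j$ is the tile of the index $\kappa$.
\end{enumerate}
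\end{lem}

\textbf{Proof.} Take $j=0$. Group the indices $((k',l'),i)$ of $\Phi_{-m}$ according to $k'$ and the integer part $l$ of $l'/M$. By (\ref{sparse}), a group has at most $CM^{d-\eta}\le M^d$ members. The point $Mk'$ is at distance greater than $M^2/4$ from the complement of the set $G'$ in (\ref{incl}), where $r=1$ and $\theta=l'/M$. So the $M^d$ pairs $(k,l)$ with $k\in M(k'+[0,1)^d)$ all belong to $\Sigma$. Different groups give different pairs. We obtain an injection $\iota$ of the index set of $\Phi_{-m}$ into $\Sigma\times\{2\}$ that sends each tile to one of its descendants.

Put $Y:=\Phi_{-m}$. Let $Z$ be the family, indexed like $Y$, of the columns of $\Phi$ selected by $\iota$. Let $\Psi$ consist of the other columns of $\Phi$. These are three isometries, with $Z^*\Psi=0$ and $\Psi\Psi^*=\Pi_0-ZZ^*$. By Lemma \ref{nest}, $Z^*Y\approx0$ and $\Pi_0Y\approx Y$. Therefore the self-adjoint operator
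$$
H:=1-(Y-Z)(Y-Z)^*
$$
satisfies $H^2\approx1$, $HZ\approx Y$, $HY\approx Z$ and $H\Pi_0\approx\Pi_0H$.

Put $W_0:=(1-YY^*)H\Psi$. Since $Y^*H\Psi\approx Z^*\Psi=0$, we have $W_0\approx H\Psi$. Hence
$$
W_0^*W_0\approx1,\qquad W_0W_0^*\approx H(\Pi_0-ZZ^*)H\approx\Pi_0-YY^* .
$$
Item 2 is immediate from the definition of $W_0$. By (\ref{move}), the columns of $Y$ are localized, with constants $CM^s$, on the tiles of level $0$ given by $\iota$. Item 3 follows from (\ref{oper}). $\Box$

\begin{teo}\label{suf}
If $(P_n)$ or $(P_n^t)$ is of wavelet type, then there is an orthonormal basis of $L_2(\R^d)$ that is $p$-localized on $(P_n)$.
\end{teo}

\textbf{Proof.} In view of (\ref{move}) and the map $\mathcal J$, it suffices to find a basis that is $p$-localized on the forest $\F$. Consider the columns $w_\kappa$ of all the $W_j$ together.

We first prove completeness. Put $N_j:=W_jW_j^*-\Pi_j+\Pi_{j-m}$. These operators are self-adjoint, and $N_j\approx0$. For $r\ge2$, (\ref{N}) and the identity $W_j^*=W_j^*(1-\Pi_{j-m})$ give $\|N_j\Pi_{j-rm}\|\le C_KM^{-(r-1)K}$. By item 2 of Lemma \ref{wav}, and since $K$ is arbitrary,
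$$
\|N_jN_{j-rm}\|\le C_KM^{-(r+1)K},\qquad r\ge0 .
$$
By the Cotlar--Stein lemma, for large $M$ all finite sums of the $N_j$ have norm at most $1/2$. The differences $\Pi_j-\Pi_{j-m}$ telescope, so Lemma \ref{nest} gives $\sum_j\|W_j^*f\|^2\ge\|f\|^2/2$. Thus the $w_\kappa$ are complete.

Let $G$ be their Gram matrix, and let the levels of $\kappa$ and $\kappa'$ differ by $rm$, $r\ge0$. Items 1 and 2 of Lemma \ref{wav} and (\ref{N}) give
$$
|(G-1)_{\kappa\kappa'}|\le C_KM^{-(r+1)K}.
$$
To get decay in $\rho$, replace $P_{\kappa'}$ by an intersecting tile of the level of $P_\kappa$. Item 3 of Lemma \ref{wav}, (\ref{move}) and (\ref{decay}) then give
$$
|(G-1)_{\kappa\kappa'}|\le CM^{C(r+1)}\rho(P_\kappa,P_{\kappa'})^{-2(a+2d+2)} .
$$
Take the geometric mean of the two bounds with a large $K$, and use (\ref{count}). We obtain $|G-1|_a\le C/M$. Fix $M$ so large that this is at most $1/2$. Then $(w_\kappa)$ is a Riesz basis, and $|G^{-1/2}|_a<\infty$ by the binomial series. The functions
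$$
e_\kappa:=\sum_{\kappa'}(G^{-1/2})_{\kappa'\kappa}\,w_{\kappa'}
$$
form an orthonormal basis that is $p$-localized on $(P_\kappa)$.

The sequence $(P_\kappa)$ runs through $\bigcup_j\Sigma_j$ with multiplicity at most two. By (F1) and the definition of $G_l$, every tile of $\Sigma_j$ is at bounded distance from $\F$. Conversely, every tile of $\F$ has, within $m$ generations, a descendant $P'$ of some level $j-m\in m\Z$. The descendant of $P'$ of level $j$ at the centre of $I_{P'}$ belongs to $\Sigma_j$. By Lemma \ref{match}, the basis can be indexed by $\F$ with bounded displacement of the tiles. $\Box$

\section{A lower bound for the uncertainty constants}

Let $d=1$, and let $(e_n)$ be an orthonormal basis that is $p$-localized on $(P_n)$, $p>2$. We return to the notation of Section 4. As in the proofs of Battle \cite{Bat1} and Steger (see \cite{GM}), we expand the commutation relation in the basis. Put
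$$
u_n:=\Delta_{e_n}\Delta_{\widehat{e_n}},\qquad s_n^2:=\Delta_{e_n}/\Delta_{\widehat{e_n}}.
$$
The numbers $u_n$ are bounded, and by the Heisenberg inequality $s_n$ is comparable to $2^{-j_n}$. For $n\ne m$ put
$$
X_{nm}:=(te_n,e_m),\quad Y_{nm}:=(-ie_n',e_m),\quad J_{nm}:=2\operatorname{Im}(\overline{X_{nm}}Y_{nm}).
$$
The matrices $X$, $Y$ are Hermitian, and $J_{mn}=-J_{nm}$. Parseval's identity and integration by parts give
\begin{equation}\label{sums}
\sum_{m\ne n}|X_{nm}|^2=u_ns_n^2,\qquad\sum_{m\ne n}|Y_{nm}|^2=u_ns_n^{-2},\qquad\sum_{m\ne n}J_{nm}=1 .
\end{equation}

\begin{lem}\label{tight}
For every $\tau>0$ there is $\lambda$ such that, for all $n$,
$$
\sum_{m:\ \rho(P_n,P_m)>\lambda}|J_{nm}|\le\tau .
$$
\end{lem}

\textbf{Proof.} Renormalize at $P_n$. This does not change $J_{nm}$, and it turns $e_n$ into the function $f_n$ of level $0$. Since $a>1$, the functions $tf_n$ and $f_n'$ lie in a compact subset of $L_2$, and $(e^{i\theta t}-1)f_n/(i\theta)\to tf_n$ as $\theta\to0$, uniformly in $n$. For $r\ge1$, Lemma \ref{local} gives
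$$
\|(1-\Pi_r)(e^{i\theta t}-1)f_n\|\le C(2^{-r}|\theta|)^\delta .
$$
Hence $\|(1-\Pi_r)tf_n\|\to0$ as $r\to\infty$, uniformly in $n$. Using translations we get in the same way $\|\Pi_{-r}f_n'\|\to0$. By the Cauchy--Schwarz inequality, the levels outside $[-r,r)$ contribute at most $\tau/2$ for large $r$. For the remaining finitely many levels use (\ref{far}). $\Box$

\begin{teo}\label{low}
$\limsup_{n\to\infty}\Delta_{e_n}\Delta_{\widehat{e_n}}\ge3/2$.
\end{teo}

\textbf{Proof.} Fix $\tau\in(0,1)$ and take $\lambda$ from Lemma \ref{tight}. Call a pair $n\neq m$ near if $\rho(P_n,P_m)\le\lambda$. For $0<\ve<1$ put
$$
w_n:=\big(\max\{1,s_n,\ve|x_n|\}\,\max\{1,s_n^{-1},\ve|\xi_n|\}\big)^{-1-\ve}.
$$
The sum of the $w_n$ over level $j$ is at most $C_\ve2^{-\ve|j|}$, so $\sum_nw_n<\infty$.

The first maximum does not depend on $s_n$ when $s_n\le1$, and the second does not depend on it when $s_n\ge1$. So the logarithm of their product is $1$-Lipschitz in $\log s_n$. For a near pair, $|x_n-x_m|/s_n$, $s_n|\xi_n-\xi_m|$ and $|\log(s_n/s_m)|$ are bounded in terms of $\lambda$. Therefore
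$$
|\log(w_n/w_m)|\le|\log(s_n/s_m)|+C_\lambda\ve .
$$
Put $y:=w_n/w_m+w_m/w_n$. Since $y^2+y-2-9(y-2)=(y-4)^2$, every near pair satisfies
\begin{align*}
\Big(\frac{w_n}{s_n^2}+\frac{w_m}{s_m^2}\Big)(w_ns_n^2+w_ms_m^2)
&=w_nw_m\Big(y+\frac{s_n^2}{s_m^2}+\frac{s_m^2}{s_n^2}\Big)\\
&\ge e^{-2C_\lambda\ve}w_nw_m(y^2+y-2)\\
&\ge9e^{-2C_\lambda\ve}(w_n-w_m)^2 .
\end{align*}
We sum over unordered pairs. By (\ref{sums}), the arithmetic-geometric mean inequality and Lemma \ref{tight},
\begin{align*}
2\sum_nw_nu_n
&=\sum_{\{n,m\}}\Big[\Big(\frac{w_n}{s_n^2}+\frac{w_m}{s_m^2}\Big)|X_{nm}|^2+(w_ns_n^2+w_ms_m^2)|Y_{nm}|^2\Big]\\
&\ge3e^{-C_\lambda\ve}\sum_{\{n,m\}\ \rm near}(w_n-w_m)J_{nm}\\
&=3e^{-C_\lambda\ve}\sum_nw_n\sum_{m\ {\rm near}\ n}J_{nm}
\ \ge\ 3e^{-C_\lambda\ve}(1-\tau)\sum_nw_n .
\end{align*}

As $\ve\to0$, we have $w_n\to\min\{s_n,s_n^{-1}\}$. The sum of these limits diverges by Theorem \ref{nec}, because a tree has $c2^j$ tiles at each large level $j$. So $\sum_nw_n\to\infty$, while $w_n\le1$. Thus finitely many terms do not affect the weighted mean of the $u_n$ in the limit, and $\limsup u_n\ge3(1-\tau)/2$. Let $\tau\to0$. $\Box$

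\end{document}
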